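\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title[Hardy--Littlewood embeddings for convex cones]{Hardy--Littlewood embeddings for tube domains: case of arbitrary convex cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the weighted Bergman spaces into which the Hardy spaces $H^p$ of the tube over an arbitrary proper convex cone embed uniformly in $p$, for a fixed ratio $q/p>1$ of exponents. The criterion is a test on ellipsoids, and its sufficiency comes from the endpoint multilinear Kakeya inequality. The theorems of Hardy--Littlewood and Duren follow on every such cone in $\R^n$, for all $p>0$ and $q/p>2-2/n$, and this range is optimal. In the appendix we obtain the exact range for each homogeneous cone and each $p$.
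\end{abstract}

\maketitle

\section{Introduction: a convex-geometric approach to Hardy--Littlewood embeddings}

A theorem of G. H. Hardy and J. E. Littlewood \cite{HL}, in its half-plane form, asserts that $H^p$ embeds into $L^{sp}(y^{s-2}\,dx\,dy)$ for all $p>0$ and $s>1$. P. Duren \cite{Duren} showed that, more generally, $H^p$ embeds into $L^{sp}(\mu)$ exactly when $\mu$ satisfies Carleson's box condition with exponent $s$.

In several variables, the half-plane is replaced by the tube $D=\R^n+i\Omega$ over an open convex cone $\Omega$ whose closure contains no line. The height $y$ is replaced by the volume $V(y)$ of $(\Ob-y)\cap(y-\Ob)$. The \emph{Hardy--Littlewood problem} is to decide when
\begin{equation}\label{HL}
\int_\Omega\int_{\R^n}|F(x+iy)|^{sp}\,V(y)^{s-2}\,dx\,dy\leq C\,\|F\|_{H^p}^{sp}\qquad\text{for all }F\in H^p(D).
\end{equation}

For an irreducible symmetric cone of rank $r$, the condition $s>2-r/n$ is necessary. D. B\'ekoll\'e, B. F. Sehba and E. L. Tchoundja \cite{BST} reduced the analogue of Duren's theorem on these cones to (\ref{HL}). They proved (\ref{HL}) when $p$ is an even integer and $s\geq2$. For such $p$ they also reached the full range of $s$ on the Lorentz cones of dimension at most $6$. M. Calzi and M. M. Peloso \cite{CP} extended the first of these results to homogeneous cones. These works rely on the Plancherel formula and on a transitive group of automorphisms. The former does not apply to general $p$, and a general cone has no automorphisms other than dilations.

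Our main result is Theorem~\ref{main}, which covers every cone and allows any Radon measure on $\Omega$ in place of $V(y)^{s-2}\,dy$. It states that the embedding holds uniformly in $p$ if and only if the measure passes a test on centred ellipsoids. For each single $p$, the same test is necessary and sufficient for the embedding to hold with values in all Banach spaces. As a consequence, we identify for each cone the critical value of $s$ beyond which (\ref{HL}) holds for all $p>0$, and we show that it never exceeds $2-2/n$. For homogeneous cones, the problem is solved for every pair $(p,s)$. For a non-homogeneous cone, scalar functions and one fixed $p$, we prove only that the test is sufficient.

Here is the plan of the article. Section~\ref{Hardy} collects the necessary convex geometry, bounds holomorphic functions by averages over convex bodies (Proposition~\ref{major}) and constructs test functions. Section~\ref{Embed} opens with an estimate for arbitrary families of such averages. The test on ellipsoids is introduced in Paragraph~\ref{principle} and the main theorem is proved in Paragraph~\ref{mainsect}. Paragraph~\ref{power} applies it to (\ref{HL}) and to Carleson measures. Homogeneous cones are treated in the \hyperref[Appendix]{appendix}.

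\section{Hardy spaces on tube domains}\label{Hardy}

\subsection{Notations}

We fix $n\geq2$ and a non-empty open convex cone $\Omega\subset\R^n$ such that $\Ob$ contains no line. We write $y\leq y'$ when $y'-y\in\Ob$. The Lebesgue measure of a set $E$ is denoted by $|E|$. Unless otherwise indicated, $a\lesssim b$ means $a\leq Cb$ with $C$ depending only on $n$ and on the exponent $s>1$.

A \emph{body} is a compact convex subset of $\R^n$ which has non-empty interior and is symmetric about $0$. All ellipsoids are bodies in this sense. A body $K$ is the unit ball of a norm $\|\cdot\|_K$, and it defines a self-adjoint averaging operator
\[A_Kf(x)=\frac{1}{|K|}\int_Kf(x+a)\,da.\]
Its \emph{John ellipsoid} $J$ satisfies $J\subset K\subset\sqrt n\,J$.

\subsection{Structural facts for convex cones}

\subsubsection{Order intervals}

To $y\in\Omega$ we attach the body
\[T_y=\left\{x\in\R^n\;,\;-y\leq x\leq y\right\},\]
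so that $V(y)=|T_y|$. Clearly $y\in T_y$ and $T_{ty}=tT_y$ for $t>0$, and $y\leq y'$ implies $T_y\subset T_{y'}$. For $0<\delta<1$, the set
\begin{equation}\label{Mac}
y+\delta T_y=\left\{y'\;,\;(1-\delta)y\leq y'\leq(1+\delta)y\right\}
\end{equation}
is a compact neighbourhood of $y$ in $\Omega$. In particular, $V$ is continuous.

\begin{notation}
We put $M_y=y+\frac12T_y$ and, for any body $B$,
\[\Omega(B)=\left\{y\in\Omega\;,\;T_y\subset B\right\}.\]
\end{notation}

The set $\Omega(B)$ is contained in $B$, and it is closed in $\Omega$ by (\ref{Mac}).

\begin{lemma}\label{form}
For each $y\in\Omega$ there is a linear form $\xi_y$ such that $\xi_y(y)=1$ and $\|\eta\|_{T_y}\leq n\,\xi_y(\eta)$ for all $\eta\in\Ob$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of linear forms which are non-negative on $\Omega$ and equal to $1$ at $y$. It is compact, convex and of dimension $n-1$. By duality, $\|\eta\|_{T_y}=\max_{\xi\in\Sigma}|\xi(\eta)|$. Let $\xi_y$ be the centroid of $\Sigma$. By Minkowski's inequality for centroids, $\xi_y-\frac{1}{n-1}(\xi-\xi_y)$ belongs to $\Sigma$ whenever $\xi$ does. Evaluating at $\eta\in\Ob$ gives $0\leq\xi(\eta)\leq n\,\xi_y(\eta)$.
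\end{proof}

\subsubsection{Negative powers of the volume}

Let $L\subset\R^d$ be compact and convex with non-empty interior, and let $u_L(w)=|L\cap(2w-L)|$ be its Macbeath function. We shall use the classical estimate
\begin{equation}\label{wet}
\left|\left\{w\in L\;,\;u_L(w)\leq\varepsilon|L|\right\}\right|\leq C_d\,\varepsilon^{2/(d+1)}\,|L|\qquad(\varepsilon>0).
\end{equation}
It combines the upper bound for the volume of the wet part of $L$ with the comparison between $u_L$ and the volume of minimal caps; see \cite{BL} and \cite{Barany}. For $d=1$ it is immediate.

\begin{proposition}\label{negative}
For $0<\beta<2/n$ and every ellipsoid $B$,
\[\int_{\Omega\cap B}V(y)^{-\beta}\,dy\leq C_{n,\beta}\,|B|^{1-\beta}.\]
\end{proposition}

\begin{proof}
A linear map $g$ applied to $\Omega$ and $B$ multiplies both sides by $|\det g|^{1-\beta}$. We may therefore assume that $B$ is the Euclidean unit ball. Split $\Omega\cap B$ into $2n$ parts according to the index and the sign of a coordinate of largest modulus. By symmetry, it is enough to treat the points $y=t(1,w)$ with $0<t\leq1$ and $w$ in
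\[L=\left\{w\in[-1,1]^{n-1}\;,\;(1,w)\in\Ob\right\}.\]
We may assume that $|L|>0$.

If $(1,w)\in\Omega$, then $T_{(1,w)}$ contains $\pm(1,w)$ and all the points $(0,a)$ such that $w\pm a\in L$. Taking the convex hull, we find $V(1,w)\geq\frac2n\,u_L(w)$. The contribution of this part is thus at most a constant times
\[\int_0^1t^{n-1-n\beta}\,dt\int_Lu_L(w)^{-\beta}\,dw.\]
The first integral is finite since $\beta<1$. By (\ref{wet}) with $d=n-1$, the second one is at most $C_{n,\beta}|L|^{1-\beta}$, and $|L|\leq2^{n-1}$.
\end{proof}

\subsection{Hardy spaces}

\begin{definition}
Let $0<p<\infty$ and let $X$ be a complex Banach space. The \emph{Hardy space} $H^p(D;X)$ consists of the holomorphic functions $F:D\longrightarrow X$ such that
\[\|F\|_{H^p}^p=\sup_{y\in\Omega}\int_{\R^n}\|F(x+iy)\|_X^p\,dx<\infty.\]
We write $H^p(D)$ when $X=\C$.
\end{definition}

For upper bounds, we only use the fact that $\|F\|_X^\delta$ is continuous and plurisubharmonic for every $\delta>0$.

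\subsubsection{Majorisation by averages}

For $z=x+iy\in D$, let $Q_z=(x+\frac12T_y)+iM_y$. Any continuous plurisubharmonic function $v\geq0$ on $D$ satisfies
\begin{equation}\label{submean}
v(z)\leq\frac{C_n}{V(y)^2}\int_{Q_z}v(x'+iy')\,dx'\,dy'.
\end{equation}
Indeed, choose real coordinates in which the John ellipsoid of $T_y$ is the unit ball. Then $Q_z$ contains the ball of $\C^n$ with centre $z$ and radius $\frac12$, whose volume is comparable to $V(y)^2$.

\begin{proposition}\label{major}
Let $v\geq0$ be continuous and plurisubharmonic on $D$, with $\sup_{y\in\Omega}\|v(\cdot+iy)\|_{L^n}<\infty$. Fix $e\in\Omega$ and put $f=v(\cdot+ie)$. Then, for $y\in\Omega$ and $1\leq q<\infty$,
\[\left\|v(\cdot+i(y+e))\right\|_{L^q}\leq C_n\left\|A_{T_y}f\right\|_{L^q}.\]
\end{proposition}

\begin{proof}
Applying (\ref{submean}) to $v^n$ shows that $V(y)\,v(x+iy)^n$ is bounded on $D$. Since $V(y+e)\geq V(e)$ for $y\in\Ob$, the function $w=v(\cdot+ie)$ is bounded and continuous on $\overline D$.

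For $x'\in\R^n$ and $\eta\in\Omega$, the function $\zeta\mapsto w(x'+\zeta\eta)$ is bounded and subharmonic on the upper half-plane, and continuous up to the real axis. Hence
\[w(x'+i\eta)\leq\frac1\pi\int_\R f(x'+t\eta)\,\frac{dt}{1+t^2}.\]
Inserting this into (\ref{submean}) for $w$ and integrating first in $x'$, we get
\[w(x+iy)\leq\frac{C_n}{|M_y|}\int_{M_y}\int_\R A_{T_y}f(x+t\eta)\,\frac{dt}{1+t^2}\,d\eta.\]
Up to a constant, the right-hand side is an average of translates of $A_{T_y}f$. The result follows from Minkowski's integral inequality.
\end{proof}

\subsubsection{Test functions}

\begin{lemma}\label{test}
Let $B$ be a body, $y\in\Omega(B)$ and $c_n=8^{-n}e^{-2n^2}$. There is an entire function $G=G_{B,y}$ such that:
\begin{enumerate}[($i$)]
\item $|G(x+i\eta)|\leq(1+\|x\|_B)^{-1}$ for all $x+i\eta\in D$;
\item $|G(x+i\eta)|\geq c_n$ if $x\in B$, $\eta\in\Omega$ and $\eta\leq2y$.
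\end{enumerate}
\end{lemma}

\begin{proof}
Choose linear forms $b_1,\dots,b_n$ in the polar body of $B$ whose determinant has maximal modulus. By Cramer's rule, every element of the polar body has coordinates in $[-1,1]$ in this basis. Hence $\|x\|_B\leq\sum_k|b_k(x)|$. Writing $\sinc\zeta=\zeta^{-1}\sin\zeta$, we set
\[G(z)=4^{-n}\,e^{in^2\xi_y(z)}\prod_{k=1}^n\sinc\frac{b_k(z)}{3}.\]
Since $|\sinc\zeta|\leq e^{|\im\zeta|}\min(1,|\zeta|^{-1})$, the $k$-th factor has modulus at most
\[\frac{4\,e^{|b_k(\eta)|}}{1+|b_k(x)|}\]
at $z=x+i\eta$. Moreover $|b_k(\eta)|\leq\|\eta\|_B\leq\|\eta\|_{T_y}\leq n\,\xi_y(\eta)$ by Lemma~\ref{form}. This proves $(i)$.

In the situation of $(ii)$, we have $\xi_y(\eta)\leq2$ and $\eta\in2T_y\subset2B$, so $|b_k(z)|\leq3$. It remains to note that $|\sinc\zeta|\geq\frac12$ for $|\zeta|\leq1$.
\end{proof}

\section{Embedding theorems}\label{Embed}

\subsection{Averages over convex bodies}

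Proposition~\ref{major} leads us to study averages over bodies whose shapes and orientations are unrelated. Our tool is the endpoint multilinear Kakeya theorem of L. Guth \cite{Guth}, in the affine invariant form due to J. Bourgain and Guth \cite{BG}. We use the statement of \cite[Theorem~1]{CV}, after a dilation. Consider a finite family of tubes $\tau$, each being the $\delta$-neighbourhood of a line with unit direction $e_\tau$. Then, for any weights $a_\tau\geq0$,
\begin{equation}\label{Kakeya}
\int_{\R^n}\Big(\sum_{\tau_1,\dots,\tau_n\ni x}a_{\tau_1}\cdots a_{\tau_n}\left|\det(e_{\tau_1},\dots,e_{\tau_n})\right|\Big)^{\frac1{n-1}}dx
\leq C_n\,\delta^n\Big(\sum_\tau a_\tau\Big)^{\frac n{n-1}}.
\end{equation}
The next lemma is only a restatement of (\ref{Kakeya}) in terms of Minkowski sums.

\begin{lemma}\label{Minkowski}
Let $K_1,\dots,K_N$ be bodies and let $g_1,\dots,g_N$ be non-negative bounded measurable functions with compact support. Put $Z(x)=\sum_jA_{K_j}g_j(x)\,K_j$. Then
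\[\int_{\R^n}|Z(x)|^{\frac1{n-1}}\,dx\lesssim\Big(\sum_j\|g_j\|_{L^1}\Big)^{\frac n{n-1}}.\]
\end{lemma}

\begin{proof}
By John's theorem, $K_j$ is contained in a rectangular box $P_j=\sum_{k=1}^n[-v_{jk},v_{jk}]$ with $|P_j|\lesssim|K_j|$. Fix $0<\delta\leq\min_{j,k}|v_{jk}|$, and partition $\R^n$ into cubes $Q$ with centres $x_Q$ and diameter $\delta$. If $x+K_j$ meets $Q$, then $x\in x_Q+2P_j$. Therefore
\[A_{K_j}g_j\lesssim\sum_Q\Big(\frac1{|P_j|}\int_Qg_j\Big)\,\mathbf 1_{x_Q+2P_j},\]
with finitely many non-zero terms.

For each of these terms and each $k$, cover $x_Q+2P_j$ by at most $C_n|P_j|\,|v_{jk}|^{-1}\delta^{1-n}$ tubes of radius $\delta$ parallel to $v_{jk}$. Give each of these tubes the weight $a_\tau=|v_{jk}|\,|P_j|^{-1}\int_Qg_j$. Then
\[\sum_\tau a_\tau\lesssim\delta^{1-n}\sum_j\|g_j\|_{L^1}\qquad\text{and}\qquad Z(x)\subset C_n\sum_{\tau\ni x}a_\tau[-e_\tau,e_\tau].\]
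The zonotope $\sum_{\tau\ni x}a_\tau[-e_\tau,e_\tau]$ has volume equal to $2^n/n!$ times the inner sum in (\ref{Kakeya}). When (\ref{Kakeya}) is applied, the powers of $\delta$ cancel and the lemma follows.
\end{proof}

\begin{proposition}\label{averages}
Let $s>1$, $q_0=n(s-1)+1$ and $p_0=q_0/s$. Let $K_1,\dots,K_N$ be bodies and $\nu_1,\dots,\nu_N$ positive numbers such that
\begin{equation}\label{finitetest}
\sum_{j\,:\,K_j\subset B}\nu_j\leq\Lambda\,|B|^{s-1}\qquad\text{for every ellipsoid }B.
\end{equation}
Then, for $p_0<p<\infty$ and $f\in L^p(\R^n)$,
\[\sum_j\nu_j\left\|A_{K_j}f\right\|_{L^{sp}}^{sp}\leq C_{n,s,p}\,\Lambda\,\|f\|_{L^p}^{sp}.\]
Since $1<p_0<n$, this applies in particular to $p=n$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda=1$. The map $f\mapsto(A_{K_j}f)_j$ is a contraction for the $L^\infty$ norms. By the Marcinkiewicz interpolation theorem, it is enough to prove that it is of weak type $(p_0,q_0)$ when the $j$-th copy of $\R^n$ carries the measure $\nu_j\,dx$.

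Let $f\geq0$ and $\lambda>0$. Choose bounded measurable sets $E_j\subset\{A_{K_j}f>\lambda\}$ and put
\[S=\sum_j\nu_j|E_j|,\qquad m_j=\nu_j\,A_{K_j}\mathbf 1_{E_j},\qquad m=\sum_jm_j,\qquad Z(x)=\sum_jm_j(x)K_j.\]
We have to show that $\lambda S^{1/q_0}\lesssim\|f\|_{L^{p_0}}$. The key point is the pointwise bound
\begin{equation}\label{pointwise}
m(x)^{q_0}\lesssim|Z(x)|^{s-1}.
\end{equation}

To prove it, fix $x$ with $m(x)>0$. Let $J$ be the John ellipsoid of $Z(x)$, and let $r_j$ be the least number such that $K_j\subset r_jJ$. Choose coordinates $\ell_1,\dots,\ell_n$ in which $J$ is the unit ball. Since $K_j$ is symmetric, $r_j\leq\sum_k\max_{K_j}\ell_k$. Support functions are additive under Minkowski sums, so
\[\sum_jm_j(x)\,r_j\leq\sum_{k=1}^n\max_{Z(x)}\ell_k\leq n^{3/2}.\]
By Chebyshev's inequality, the indices $j$ for which $K_j$ lies in the ellipsoid $B=2n^{3/2}m(x)^{-1}J$ account for at least half of the sum $m(x)$. As $m_j(x)\leq\nu_j$, condition (\ref{finitetest}) gives
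\[\tfrac12\,m(x)\leq|B|^{s-1}\lesssim\left(m(x)^{-n}\,|Z(x)|\right)^{s-1},\]
which is (\ref{pointwise}).

The exponent conjugate to $p_0$ is $p_0'=\frac{q_0}{(s-1)(n-1)}$. By (\ref{pointwise}) and Lemma~\ref{Minkowski} with $g_j=\nu_j\mathbf 1_{E_j}$,
\[\int_{\R^n}m^{p_0'}\lesssim\int_{\R^n}|Z(x)|^{\frac1{n-1}}\,dx\lesssim S^{\frac n{n-1}},\]
that is $\|m\|_{L^{p_0'}}\lesssim S^{1-1/q_0}$. Finally,
\[\lambda S\leq\sum_j\nu_j\int_{E_j}A_{K_j}f=\int_{\R^n}f\,m\lesssim\|f\|_{L^{p_0}}\,S^{1-1/q_0}.\]
Since $S$ is finite, this is the required estimate.
\end{proof}

\subsection{Testing on ellipsoids: principle}\label{principle}

Let $\nu$ be a positive Radon measure on $\Omega$ and let $s>1$. We shall compare an analytic quantity with a geometric one.

\begin{definition}
The \emph{embedding constant} $\mathcal K_p(X)\in[0,\infty]$ is the least $\mathcal K$ such that
\[\int_\Omega\int_{\R^n}\|F(x+iy)\|_X^{sp}\,dx\,d\nu(y)\leq\mathcal K\,\|F\|_{H^p}^{sp}\qquad\text{for all }F\in H^p(D;X).\]
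The \emph{testing constant} is
\[[\nu]_s=\sup_B\frac{\nu(\Omega(B))}{|B|^{s-1}},\]
where $B$ runs over all ellipsoids.
\end{definition}

A single function from Lemma~\ref{test} is known to be large only over the part of $\Omega(B)$ lying below $2y$. To test all of $\Omega(B)$, many such functions have to be combined. The following lemma shows that the cost of doing so disappears as $p\to0$, or when the values lie in the sequence space $c_0$.

\begin{lemma}\label{cost}
Let $B$ be an ellipsoid, $y_1,\dots,y_m\in\Omega(B)$, and $Y\subset\Omega$ a Borel set such that each $y\in Y$ satisfies $y\leq2y_j$ for some $j$. Then, for all $p>0$,
\[\nu(Y)\lesssim c_n^{-sp}\,\min\left(m^{sp}\,\mathcal K_p(\C),\ \mathcal K_p(c_0)\right)|B|^{s-1}.\]
\end{lemma}

\begin{proof}
Choose an integer $k$ such that $n+1\leq kp\leq n+1+p$, and put $F_j=(G_{B,y_j})^k$. By Lemma~\ref{test},
\[\max_j|F_j(x+iy)|^p\leq(1+\|x\|_B)^{-n-1}\ \text{ on }D,\qquad\max_j|F_j|^p\geq c_n^{\,n+1+p}\ \text{ on }B+iY.\]
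The integral of $(1+\|x\|_B)^{-n-1}$ is a constant times $|B|$. Testing the embedding on $F=(F_1,\dots,F_m,0,\dots)$ therefore gives the bound involving $\mathcal K_p(c_0)$.

For the other bound, let $F=\sum_j\varepsilon_jF_j$ with independent random signs, so that $\|F\|_{H^p}^p\lesssim m^p|B|$. Since $\max(|b+a|,|b-a|)\geq|a|$, at each point $z$ we have $|F(z)|\geq\max_j|F_j(z)|$ with probability at least $\frac12$. Averaging the embedding inequality over the signs yields
\[c_n^{\,s(n+1+p)}\,|B|\,\nu(Y)\lesssim\mathcal K_p(\C)\left(m^p|B|\right)^s.\qedhere\]
\end{proof}

\subsection{Main result}\label{mainsect}

\begin{theorem}\label{main}
Let $\Omega\subset\R^n$ be an open convex cone whose closure contains no line, $\nu$ a positive Radon measure on $\Omega$, and $s>1$. The following are equivalent:
\begin{enumerate}[(1)]
\item $[\nu]_s<\infty$;
\item $\sup_{p>0}\mathcal K_p(\C)<\infty$;
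\item $\mathcal K_p(c_0)<\infty$ for some $p>0$;
\item $\mathcal K_p(X)<\infty$ for every $p>0$ and every Banach space $X$.
\end{enumerate}
More precisely, with constants depending only on $n$ and $s$,
\begin{equation}\label{twosided}
\sup_{p,X}\mathcal K_p(X)\lesssim[\nu]_s\lesssim\liminf_{p\to0}\mathcal K_p(\C).
\end{equation}
\end{theorem}

\begin{proof}
Assume that $[\nu]_s<\infty$ and let $F\in H^p(D;X)$. The function $v=\|F\|_X^{p/n}$ satisfies the hypotheses of Proposition~\ref{major}. Fix $e\in\Omega$ and put $f=v(\cdot+ie)$, so that $\|f\|_{L^n}^n\leq\|F\|_{H^p}^p$.

Let $Y\subset\Omega$ be compact. Partition it into finitely many Borel sets $Y_j$, each contained in some $M_{y_j}$, and discard those of $\nu$-measure zero. Put $K_j=\frac32T_{y_j}$ and $\nu_j=\nu(Y_j)$. By (\ref{Mac}),
\[\tfrac13K_j\subset T_y\subset K_j\qquad\text{for }y\in Y_j.\]
This has two consequences. First, $A_{T_y}f\leq3^nA_{K_j}f$ for $y\in Y_j$. Secondly, $K_j\subset B$ implies $Y_j\subset\Omega(B)$, so that (\ref{finitetest}) holds with $\Lambda=[\nu]_s$. We now apply Proposition~\ref{major} with $q=sn$, then Proposition~\ref{averages} to $f\in L^n$:
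\begin{align*}
\int_Y\int_{\R^n}\|F(x+i(y+e))\|_X^{sp}\,dx\,d\nu(y)&=\int_Y\|v(\cdot+i(y+e))\|_{L^{sn}}^{sn}\,d\nu(y)\\
&\lesssim\sum_j\nu_j\left\|A_{K_j}f\right\|_{L^{sn}}^{sn}\\
&\lesssim[\nu]_s\,\|F\|_{H^p}^{sp}.
\end{align*}
None of the constants depends on $p$ or $X$. Let $e\to0$, using Fatou's lemma, and then let $Y$ exhaust $\Omega$. This proves the first inequality in (\ref{twosided}).

Conversely, let $B$ be an ellipsoid and $Y$ a compact subset of $\Omega(B)$. It is covered by finitely many sets $M_{y_1},\dots,M_{y_m}$ with $y_j\in Y$, so Lemma~\ref{cost} applies with $m$ independent of $p$. As $(m/c_n)^{sp}\to1$ when $p\to0$, we obtain
\[\nu(Y)\lesssim|B|^{s-1}\liminf_{p\to0}\mathcal K_p(\C).\]
The lemma also gives $\nu(Y)\lesssim c_n^{-sp}\,\mathcal K_p(c_0)\,|B|^{s-1}$ for each $p$. Taking suprema over $Y$ and $B$, we get the second inequality in (\ref{twosided}) and the implication $(3)\Rightarrow(1)$. The other implications follow from (\ref{twosided}).
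\end{proof}

\subsection{Power weights and Carleson measures}\label{power}

We return to (\ref{HL}), which corresponds to the measure $d\nu_s=V(y)^{s-2}\,dy$.

\begin{definition}
For $R\geq1$, let
\[N(R)=\sup_B\int_{\{y\in\Omega(B)\,,\,V(y)\geq|B|/R\}}\frac{dy}{V(y)},\]
where $B$ runs over all ellipsoids. The \emph{packing exponent} of $\Omega$ is
\[\sigma(\Omega)=\limsup_{R\to\infty}\frac{\log N(R)}{\log R}.\]
\end{definition}

Each $M_y$ has measure comparable to $1$ for $dy/V(y)$. Thus $N(R)$ measures how many essentially distinct order intervals can lie in one ellipsoid while each filling a proportion $1/R$ of it.

\begin{theorem}\label{critical}
The exponent $\sigma=\sigma(\Omega)$ satisfies $0\leq\sigma\leq1-2/n$. Moreover:
\begin{enumerate}[(1)]
\item if $s>1+\sigma$, then (\ref{HL}) holds for all $p>0$;
\item if $1<s<1+\sigma$, then (\ref{HL}) fails for all $p<\dfrac{1+\sigma-s}{s\sigma}$;
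\item if $s>2-2/n$, then (\ref{HL}) holds for every cone and all $p>0$, with a constant depending only on $n$ and $s$.
\end{enumerate}
\end{theorem}

\begin{proof}
The function $N$ is non-decreasing and positive for large $R$, so $\sigma\geq0$. Let $0<\beta<2/n$. Where $V\geq|B|/R$, we have $V^{-1}\leq(R/|B|)^{1-\beta}V^{-\beta}$. Proposition~\ref{negative} then gives
\begin{equation}\label{Nbound}
N(R)\leq C_{n,\beta}\,R^{1-\beta},
\end{equation}
hence $\sigma\leq1-2/n$.

On $\Omega(B)$ we have $V\leq|B|$. Splitting this set according to $2^{-k-1}|B|<V\leq2^{-k}|B|$, we find
\[[\nu_s]_s\leq\sum_{k\geq0}2^{-k(s-1)}N(2^{k+1}).\]
Together with Theorem~\ref{main}, this proves (1). It also proves (3), by (\ref{Nbound}) with $\beta>2-s$.

To prove (2), assume that (\ref{HL}) holds for some $p$ and some $s>1$. Fix $B$ and $R$, and let $Y=\{y\in\Omega(B)\,,\,V(y)\geq|B|/R\}$. Consider points $y_1,\dots,y_m$ of $Y$ such that the sets $U_j=y_j+\frac13T_{y_j}$ are pairwise disjoint. Put $B'=\frac43B$. By (\ref{Mac}),
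\[U_j\subset\left\{y\in\Omega(B')\;,\;V(y)\geq\frac{|B'|}{2^nR}\right\}\qquad\text{and}\qquad\int_{U_j}\frac{dy}{V(y)}\geq4^{-n}.\]
It follows that $m\leq4^nN(2^nR)$, and we may take the family to be maximal. For any $y\in Y$, the set $y+\frac13T_y$ then meets some $U_j$, which implies $y\leq2y_j$. By Lemma~\ref{cost},
\[\int_Y\frac{dy}{V(y)}\leq\Big(\frac R{|B|}\Big)^{s-1}\nu_s(Y)\leq C\,R^{s-1}N(2^nR)^{sp},\]
where $C$ is independent of $B$ and $R$. Taking the supremum over $B$, then logarithms, we get $\sigma\leq s-1+sp\,\sigma$. This is (2).
\end{proof}

The range in (3) cannot be enlarged, as the Lorentz cone shows (Theorem~\ref{homog}). We now deduce the analogue of Duren's theorem. The \emph{Carleson box} at $z=x+iy\in D$ is
\[\mathcal R_z=\left\{x'+iy'\in D\;,\;x'-x\in T_y\;,\;y'\leq2y\right\}.\]

\begin{corollary}\label{Durencor}
Let $p>0$ and $q/p>1+\sigma(\Omega)$, which is always the case if $q/p>2-2/n$. For a positive Radon measure $\mu$ on $D$, the space $H^p(D)$ embeds continuously into $L^q(\mu)$ if and only if
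\[\sup_{z=x+iy\in D}\frac{\mu(\mathcal R_z)}{V(y)^{q/p}}<\infty.\]
\end{corollary}

\begin{proof}
For necessity, take $F=G_{T_y,y}(\cdot-x)^k$ with $kp\geq n+1$. By Lemma~\ref{test}, we have $\|F\|_{H^p}^p\lesssim V(y)$ and $|F|\geq c_n^k$ on $\mathcal R_z$.

For sufficiency, observe that if $z'=x'+iy'\in Q_z$, then $z\in\mathcal R_{z'}$ and $V(y')\leq(3/2)^nV(y)$. Applying (\ref{submean}) to $|F|^q$ and using Fubini's theorem, we get
\[\int_D|F|^q\,d\mu\lesssim\int_D|F(z')|^q\,\frac{\mu(\mathcal R_{z'})}{V(y')^2}\,dx'\,dy'.\]
We conclude by Theorem~\ref{critical} with $s=q/p$.
\end{proof}

The passage from (\ref{HL}) to Corollary~\ref{Durencor} follows \cite[Theorem~1.1]{BST}, where the case of the disc is credited to O. Blasco. Measures of the form $dx\,d\nu(y)$ were studied for $H^2$ on symmetric cones in \cite{BS}. For Hilbertian spaces on general cones, a necessary kernel test is recorded in \cite{LQ}. On the real-variable side, testing a measure on boxes of arbitrary shape goes back to D. M. Oberlin \cite{Oberlin}. The idea of combining such a non-concentration condition with an inequality of Guth type, in order to obtain linear $L^p$-improving estimates, is due to P. T. Gressman \cite{Gressman1,Gressman2}, who developed it for algebraic Radon-like operators. Proposition~\ref{averages} adapts it to arbitrary translation invariant families of convex bodies.

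\section{Appendix: homogeneous cones and Gamma factors}\label{Appendix}

When the linear automorphisms of $\Omega$ act transitively, the test on ellipsoids can be checked through the Fourier--Laplace transform of the powers of $V$. This settles (\ref{HL}) for each $p$ separately. In this section, constants may depend on $\Omega$.

\subsection{Structure and notation}

Let $\Omega$ be homogeneous of rank $r$, with open dual cone $\Omega^*$. Let $m_{j,k}$ be the dimensions of the off-diagonal blocks of the associated $T$-algebra, with the conventions of \cite{CP}, and put
\[m_j=\sum_{k>j}m_{j,k},\qquad m_j'=\sum_{k<j}m_{j,k},\qquad d_j=1+\frac{m_j+m_j'}2,\qquad\sigma_0=\max_j\frac{m_j}{2d_j}.\]
Note that $0\leq\sigma_0<1$. For $\zeta\in\Omega^*+i\R^n$, let
\[\mathcal S(\zeta)=\int_\Omega e^{-\zeta\cdot y}\,dy.\]
An automorphism $g$ of $\Omega$ satisfies $V(gy)=|\det g|\,V(y)$. Hence $V$ is a constant times the generalised power function of exponent $(d_1,\dots,d_r)$. We use the following results of S. G. Gindikin \cite{Gindikin} (see also \cite{CP}).
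\begin{itemize}
\item The function $\mathcal S$ does not vanish on $\Omega^*+i\R^n$, and $\mathcal S^2$ is rational.
\item For $\zeta\in\Omega^*+i\R^n$, the integral below converges absolutely if and only if $\re z>\sigma_0$, and then
\begin{equation}\label{Gind}
\int_\Omega e^{-\zeta\cdot y}\,V(y)^{z-1}\,dy=\gamma(z)\,\mathcal S(\zeta)^z,\qquad\gamma(z)=a\,e^{bz}\prod_{j=1}^r\Gamma\Big(d_jz-\frac{m_j}2\Big),
\end{equation}
where $a>0$ and $b\in\R$ are constants and $\log\mathcal S$ is real on $\Omega^*$.
\end{itemize}

\begin{lemma}\label{arg}
The function $\im\log\mathcal S$ is bounded on $\Omega^*+i\R^n$.
\end{lemma}

\begin{proof}
Write $\mathcal S^2$ as a quotient of polynomials, and fix $\xi_0\in\Omega^*$ at which the denominator does not vanish. For $\zeta$ in the tube, $t\mapsto\mathcal S^2(\xi_0+t(\zeta-\xi_0))$ is a rational function of bounded degree with no zero or pole in $[0,1]$. The argument of each of its linear factors varies by less than $\pi$ on $[0,1]$.
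\end{proof}

\subsection{Determination of the critical exponent}

\begin{theorem}\label{homog}
Let $\Omega$ be homogeneous, $p>0$ and $s>1$. Then (\ref{HL}) holds if and only if $s>1+\sigma_0$. In particular,
\[\sigma(\Omega)=\max_j\frac{m_j}{2+m_j+m_j'}.\]
\end{theorem}

\begin{proof}
Assume (\ref{HL}). Fix $y_1\in\Omega$ and let $Y=\{y\in\Omega\,,\,y\leq y_1\}$. Lemma~\ref{cost}, with $m=1$ and an ellipsoid containing $T_{y_1}$, shows that $\nu_s(Y)<\infty$. The set $Y$ contains all the points of $\Omega$ close to $0$, and $\nu_s(tY)=t^{n(s-1)}\nu_s(Y)$. Hence the integral in (\ref{Gind}) converges at $z=s-1$, which forces $s>1+\sigma_0$.

Conversely, let $s>1+\sigma_0$. By Theorem~\ref{main}, it is enough to show that $[\nu_s]_s<\infty$. If $s\geq2$, this is clear, because $\Omega(B)\subset B$ and $V\leq|B|$ on $\Omega(B)$. If $s<2$, we use analytic interpolation, as in the classical estimates for Riesz distributions \cite{Strichartz}.

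Let $B$ be an ellipsoid and $\varphi(y)=\exp(-\|y\|_B^2)$. There is a Gaussian probability measure $\rho$ such that $\varphi(y)=\int e^{-i\xi\cdot y}\,d\rho(\xi)$. For $\epsilon\in\Omega^*$, define
\[\Phi(z)=\int_{\R^n}\mathcal S(\epsilon+i\xi)^z\,d\rho(\xi),\qquad0\leq\re z\leq1.\]
We have $|\mathcal S(\epsilon+i\xi)|\leq\mathcal S(\epsilon)$. By Lemma~\ref{arg}, the function $e^{z^2}\Phi(z)$ is therefore bounded and continuous on this strip, and holomorphic inside. The same lemma gives
\[|\Phi(it)|\leq e^{C|t|}\qquad(t\in\R).\]
For $\re z>\sigma_0$, formula (\ref{Gind}) and Fubini's theorem show that
\[\gamma(z)\,\Phi(z)=\int_\Omega e^{-\epsilon\cdot y}\,\varphi(y)\,V(y)^{z-1}\,dy.\]
By Stirling's formula, it follows that
\[|\Phi(1+it)|\leq\frac1{|\gamma(1+it)|}\int_{\R^n}\varphi\leq Ce^{C|t|}\,|B|.\]
In both estimates, $C$ is independent of $\epsilon$ and $B$. The three lines theorem applied to $e^{z^2}\Phi(z)$ now yields $|\Phi(s-1)|\leq C|B|^{s-1}$. Since $\varphi\geq e^{-1}$ on $B$, letting $\epsilon\to0$ along a ray gives
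\[\nu_s(\Omega(B))\leq\int_{\Omega\cap B}V(y)^{s-2}\,dy\leq C\,\gamma(s-1)\,|B|^{s-1},\]
as required. The equality $\sigma(\Omega)=\sigma_0$ follows by comparison with Theorem~\ref{critical}.
\end{proof}

\subsection{Conclusion}

For an irreducible symmetric cone, every $d_j$ equals $n/r$ and $\max_jm_j=2(n/r-1)$. The condition of Theorem~\ref{homog} is then $s>2-r/n$. For the Lorentz cone in dimension $n\geq3$ it is $s>2-2/n$, so this cone has the largest packing exponent among all cones of its dimension.

For any homogeneous cone, $s>1+\sigma_0$ is precisely the condition for the weighted Bergman space in (\ref{HL}) to be non-zero (see \cite{CP}). On these cones, the Hardy--Littlewood embedding and Duren's criterion thus hold for every $p>0$ whenever that space is non-zero. For a non-homogeneous cone with $1<s<1+\sigma(\Omega)$, Theorem~\ref{critical} excludes small $p$, and we leave open which larger values of $p$ are admissible.

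\end{document}
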